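\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,enumitem,slashed}
\usepackage[UKenglish]{babel}
\usepackage[margin=2.6cm]{geometry}
\usepackage[hidelinks]{hyperref}
\setlist[enumerate,1]{label=(\roman*)}

\numberwithin{equation}{section}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{mtheorem}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Cone}{\mathrm{C}}
\newcommand{\gtwo}{\texorpdfstring{\ensuremath{\mathrm{G}_2}}{G2}}
\newcommand{\Lie}[1]{\mathfrak{#1}}
\newcommand{\Kop}{\mathsf{K}}
\newcommand{\Gop}{\mathsf{G}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Rm}{Rm}
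\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Area}{Area}

\begin{document}

\title[Toric ALC \gtwo--manifolds]{Toric ALC \gtwo--manifolds from the collapsed to the conical limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a global existence and uniqueness theorem for complete \gtwo--holonomy metrics with ALC (asymptotically locally conical) asymptotics. On a circle bundle over a toric crepant resolution of a Calabi--Yau cone there is exactly one $T^3$--invariant ALC \gtwo--metric for every admissible K\"ahler class and every length of the circle at infinity. Such metrics were previously known only for very short circles or in cohomogeneity one. As the circle becomes long they converge, along subsequences, to complete \gtwo--metrics with Euclidean volume growth. We also characterise these metrics among ALC \gtwo--manifolds without assuming toric symmetry.

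The proof is by a continuity method. The a priori estimates come from the interplay between Cheeger--Colding theory and the multi-moment map of the torus action.
\end{abstract}

\maketitle

\section*{Introduction}

The end of an ALC (asymptotically locally conical) manifold resembles a circle bundle over a Riemannian cone, with fibres of constant length. In 4-dimensional hyperk\"ahler geometry, the ALC spaces for which this bundle is principal are completely understood: by Minerbe \cite{Minerbe} they are the multi-Taub--NUT spaces. Such a space is determined by its periods and the length of its circle at infinity, and every length occurs. When the length tends to zero the metric collapses, and when it tends to infinity the metric becomes ALE.

In dimension 7 the analogous picture for metrics with holonomy \gtwo{} has been established only under cohomogeneity-one symmetry, where the equations are ODEs: see Foscolo--Haskins--Nordstr\"om \cite{FHN2} and the references there. Otherwise the theory is perturbative. In \cite{FHN1} the same authors constructed ALC \gtwo--metrics on circle bundles over asymptotically conical (AC) Calabi--Yau 3-folds, provided that the circle is sufficiently short. In \cite{FHN3} they showed that ALC \gtwo--metrics have smooth moduli spaces and that, in the cyclic case, they always admit a circle action. These results leave two basic questions open. Do the collapsed families continue to arbitrarily long circles? Is an ALC \gtwo--metric determined by its periods and its asymptotic model? Both questions call for a priori estimates, and \gtwo--geometry has no counterpart of Yau's estimates.

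In this paper we answer both questions for torus-invariant metrics over toric Calabi--Yau 3-folds. The orbit space has dimension 4, so the problem is a nonlinear system of PDEs.

\subsection*{Main results}

Let $(\Cone,\omega_\Cone,\Omega_\Cone)$ be a toric Calabi--Yau cone of complex dimension 3, different from $\C^3$, with smooth cross-section $\Sigma$. It is described by a lattice polygon $\Pi$ with $n$ vertices and primitive edges, and by Futaki--Ono--Wang \cite{FOW} all such polygons occur. Let $B$ be a toric crepant resolution of $\Cone$ and let $M\to B$ be a principal circle bundle. The 2-torus that preserves $\Omega_\Cone$ lifts to $M$, and together with the principal circle it generates a 3-torus $T$.

We say that a $T$--invariant torsion-free \gtwo--structure $\varphi$ on $M$ is \emph{ALC with circle length} $2\pi\eps$ if, in some equivariant chart at infinity, it converges at a polynomial rate to $\eps\,\theta_\infty\wedge\omega_\Cone+\Real\Omega_\Cone$. Here $\theta_\infty$ is a connection on the circle bundle $N\to\Sigma$ at infinity. If $\xi$ denotes the vertical vector field of unit length at infinity, then $\xi\lrcorner\varphi$ descends to a symplectic form on $B$. We call its cohomology class $\kappa$ the \emph{period} of $\varphi$. The equation $d\varphi=0$ forces $c_1(M)\cup\kappa=0$.

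\begin{mtheorem}\label{mthm:main}
Let $\kappa$ be a K\"ahler class on $B$ with $c_1(M)\cup\kappa=0$. For every $\eps>0$ there exists a $T$--invariant torsion-free ALC \gtwo--structure $\varphi_{\kappa,\eps}$ on $M$ with period $\kappa$ and circle length $2\pi\eps$. It is unique up to $T$--equivariant diffeomorphisms, and it has holonomy \gtwo{} if $c_1(M)\neq0$. As $\eps\to0$ it collapses to the AC Calabi--Yau metric on $B$ in the class $\kappa$.
\end{mtheorem}

The definition of an ALC \gtwo--manifold in \cite{FHN3} demands more precise asymptotics than ours, and we show in Proposition \ref{prop:rate} that $\varphi_{\kappa,\eps}$ satisfies it. Our second result describes the other end of these families.

\begin{mtheorem}\label{mthm:large}
Assume that $c_1(M)\neq0$. Every sequence $\eps_i\to\infty$ has a subsequence along which the following pointed limits exist.
\begin{enumerate}
\item $(M,\eps_i^{-1}\varphi_{\kappa,\eps_i})$ converges smoothly to a complete metric on $M$ with holonomy \gtwo, Euclidean volume growth and quadratic curvature decay.
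\item $(M,\eps_i^{-3}\varphi_{\kappa,\eps_i})$ converges to a \gtwo--space with exactly one singular point, whose complement is diffeomorphic to $(0,\infty)\times N$.
\end{enumerate}
The tangent cone at infinity in \textup{(i)} and the tangent cone at the singular point in \textup{(ii)} are unique, and each is the cone over a smooth $T$--invariant nearly K\"ahler structure on $N$.
\end{mtheorem}

For the small resolution of the conifold and for $K_{\mathbb{P}^1\times\mathbb{P}^1}$, Theorem \ref{mthm:main} recovers the $\mathbb{D}_7$ and $\mathbb{C}_7$ families of \cite{FHN2}. In general $b_2(B)-b_4(B)=b_2(\Sigma)=n-3$, so nontrivial bundles $M$ exist whenever $n\geq4$ and $\kappa$ is rational, and then $b_2(N)=n-4$. Thus \emph{every $b\geq0$ is the second Betti number of the smooth cross-section at infinity of a complete \gtwo--holonomy manifold with Euclidean volume growth}. By comparison, the cones of the AC examples in \cite{BS,FHN2} all have locally homogeneous cross-sections. Zhou \cite{Zhou} has very recently constructed infinitely many nearly K\"ahler structures on $S^2\times S^4$ by gluing, and has outlined a gluing construction of $T^3$--invariant ones with any $b_2\geq1$.

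The third result assumes toric symmetry only for the tangent cone at infinity.

\begin{mtheorem}\label{mthm:class}
Let $(M',\varphi')$ be an ALC \gtwo--manifold of cyclic type, in the sense of \cite{FHN3}, with tangent cone at infinity $\Cone$. Then its circle action extends to an action of $T^3$. If the circle acts freely, then
\[
\chi(M'/S^1)\leq 2\Area(\Pi),
\]
with equality if and only if $(M',\varphi')$ is one of the manifolds of Theorem \ref{mthm:main}.
\end{mtheorem}

We do not treat non-toric cones or circle actions with fixed points. We also do not prove that the limits in Theorem \ref{mthm:large} approach their tangent cones at a polynomial rate.

\subsection*{A priori estimates}

We deform in the parameter $\eps$. Written on $B$, the equations remain regular at $\eps=0$, where they reduce to the Calabi--Yau condition. Openness uses Joyce's reformulation of the torsion-free condition \cite[\S10.3]{Joyce}, and local uniqueness uses the gauge fixing of Nordstr\"om \cite{Nordstrom}, as in \cite[\S7]{FHN3}. The new content is compactness. Once it is known, increasing $\eps$ from $0$ gives existence and decreasing $\eps$ to $0$ gives uniqueness.

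By Madsen--Swann \cite{MS}, multi-moment maps identify the orbit space locally with $\R^4$, and the non-free orbits form a trivalent graph. In our setting this graph is determined by cohomological data; compare Dixon--Madsen--Swann \cite{DMS}. We prove that curvature cannot concentrate over a region that meets only the edges at one vertex. Over such a region the circle has infinite order in the fundamental group. A volume comparison in the spirit of Anderson \cite{AndersonTop} then shows that the circle generates a translation on every singular tangent cone. The remaining singularity models would need more edges than are available.

We must also prevent the ALC end from receding to infinity. If it did, a blow-down would give a Calabi--Yau metric with the same graph as $\Cone$ and an unknown singularity at the origin. We show that this metric is $\Cone$ itself. The argument improves K\"ahler potentials from one scale to the next, following Sz\'ekelyhidi \cite{Sz}, and uses the invariant holomorphic function as a barrier at the singularity.

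\subsection*{Organisation of the paper}

Part \ref{part1} sets up the problem and develops the perturbative theory. Part \ref{part2} contains the a priori estimates and the proof of Theorem \ref{mthm:main}. Part \ref{part3} proves Theorems \ref{mthm:large} and \ref{mthm:class}.

\part{The perturbative theory}\label{part1}

\section{Toric ALC \gtwo--manifolds}\label{sec:setup}

In this preliminary section we formulate the problem on $B$ and describe the orbit space of a solution.

\subsection{Toric Calabi--Yau cones}

Let $T^2$ be the subtorus that preserves $\Omega_\Cone$, with generators $X_1,X_2$. Define homogeneous functions $\nu=(\nu_1,\nu_2)$ and $z$ on $\Cone$, of degrees $2$ and $3$, by $d\nu_j=X_j\lrcorner\omega_\Cone$ and $dz=\Omega_\Cone(X_1,X_2,\cdot)$. Set $m_\Cone=(\nu,z)\colon\Cone\to\R^2\times\C=\R^4$. Every $T^2$--invariant holomorphic function is a function of $z$.

The resolution $B$ corresponds to a unimodular triangulation of $\Pi$. It is simply connected and has no odd real cohomology, and $H^1(\Sigma)=0=H^4(\Sigma)$. Every K\"ahler class on $B$ contains a Calabi--Yau metric asymptotic to $\Cone$ at a polynomial rate \cite{Goto,vC}, and this metric is $T^2$--invariant by \cite[Theorem 3.1]{CH}.

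The \emph{rate} of a homogeneous form on $\Cone$ is the degree of its pointwise norm.

\begin{lemma}\label{lem:cone}
The following hold on $\Cone\setminus\{0\}$.
\begin{enumerate}
\item Homogeneous harmonic functions of degree in $(-4,1)$ are constant. The $T^2$--invariant ones of degree in $(0,2]$ are the linear combinations of $\nu_1,\nu_2$.
\item Homogeneous closed and coclosed $1$-forms have rate outside $(-5,0)$. Homogeneous closed and coclosed $2$-forms of rate in $(-6,0)$ are pull-backs of harmonic forms on $\Sigma$ and have rate $-2$. A closed and coclosed $3$-form $\rho$, homogeneous of rate $-3$, is determined by the classes of $\rho$ and $\ast\rho$ in $H^3(\Sigma)$.
\item Let $\rho$ be a closed and coclosed $3$-form, homogeneous of rate $\lambda\in(-3,0)$. If $\rho$ is $T^2$--invariant, or if $\lambda<-1$, then $\rho=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (ii) and the first statement in (i) hold on every Calabi--Yau cone \cite[\S6.3]{FHN3}. By \cite[Corollary 3.6]{CH} and \cite[Theorem 2.14]{HS}, a harmonic function of degree in $(0,2]$ is the sum of a pluriharmonic function and, in degree $2$, the Hamiltonian of a holomorphic Killing field preserving $\Omega_\Cone$. In the invariant case the first summand vanishes because $z$ has degree $3$. The Killing field commutes with a maximal torus and so lies in the Lie algebra of $T^2$. This proves (i).

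For (iii), there are no harmonic functions or 1-forms of rate $\lambda$ \cite[\S6.3]{FHN3}. Hence $\rho$ is the real part of a closed primitive $(2,1)$-form $\rho'$. Put $U=\Cone\setminus\{0\}$. Since $\Cone$ is Cohen--Macaulay, $H^1(U,\mathcal O)=0$ and $H^1(U,TU)$ is the space of first-order deformations of $\Cone$ \cite{Schlessinger}. By Altmann \cite{Altmann}, the complex 3-torus acts on this space by the inverse of the character of $\Omega_\Cone$. Therefore dilations act trivially on $H^1(U,\Omega^2)$. They act on $\rho'$ with weight $\lambda+3\neq0$, so $\rho'=\bar\partial(W\lrcorner\Omega_\Cone)$ for a $(1,0)$ vector field $W$.

Since $\partial\rho'=0$, the divergence of $W$ is holomorphic. We make it vanish by subtracting a holomorphic multiple of the Euler field. Primitivity says that $W\lrcorner\omega_\Cone$ is $\bar\partial$-closed, so $W=\nabla^{1,0}u$, and $u$ is harmonic. Expanding $u$ in homogeneous harmonic functions, we may assume that it has degree $\lambda+2$. If $\rho$ is invariant we may also average $u$. In both cases $u$ is constant by (i).
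\end{proof}

\subsection{Solutions}

From now on all tensors on $B$ are $T^2$--invariant. We fix $\kappa$ as in Theorem \ref{mthm:main} and write $c_1=c_1(M)$.

Given a closed 2-form $F$ on $B$, introduce a symbol $\vartheta$ of degree 1 and consider expressions $\alpha=\vartheta\wedge\alpha_1+\alpha_2$, where $\alpha_1,\alpha_2$ are forms on $B$. Set $\iota\alpha=\alpha_1$, call $\alpha$ \emph{basic} if $\iota\alpha=0$, and extend $d$ by $d\vartheta=F$. The integral of a 7-form $\alpha$ is $\int_B\iota\alpha$. A \emph{gauge transformation} replaces $(\vartheta,F)$ by $(\vartheta+\beta,F+d\beta)$.

If $[F]=2\pi\eps c_1$ with $\eps>0$, these expressions are the $T$--invariant forms on $M$, with $\vartheta$ equal to $\eps$ times a connection. If $F=dA$, they are the invariant forms on $B\times\R/2\pi\Z$, with $\vartheta=dt+A$. In either case we call this 7-manifold the \emph{total space}, and we let $\xi$ be the vertical vector field with $\vartheta(\xi)=1$. We write $\psi=\Theta(\varphi)$ for the 4-form dual to a \gtwo--structure $\varphi$, and we put $\varphi_\Cone=\vartheta\wedge\omega_\Cone+\Real\Omega_\Cone$. Weighted H\"older spaces on $B$ of tensors of size $O(r^\lambda)$ are denoted by $C^{k,\alpha}_\lambda$.

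\begin{definition}
Let $s>0$ and $\eps\geq0$. A \emph{solution of type $(s,\eps)$} is a pair $(F,\varphi)$, where $\varphi$ is a \gtwo--structure with
\[
d\varphi=0=d\psi,\qquad [F]=2\pi\eps c_1,\qquad[\iota\varphi]=s\kappa,
\]
and where, in some equivariant chart identifying the ends of $B$ and $\Cone$, we have $\varphi-\varphi_\Cone\in C^\infty_a$ and $F\in C^\infty_{a-1}$ for some rate $a<0$. Two solutions are \emph{isomorphic} if they differ by an equivariant diffeomorphism of $B$ and a gauge transformation.
\end{definition}

Multiplying lengths by $\lambda$ changes the type to $(\lambda^2s,\lambda\eps)$. Each solution has a unique \emph{orthogonal gauge}, in which $\vartheta=\xi^\flat/|\xi|^2$. The squared norm of a Killing field on a Ricci-flat manifold is subharmonic, so $|\xi|\leq1$.

\subsection{The graph}

Fix a $T^2$--fixed point $p\in B$. On the total space of a solution, $X_j$ lifts to the sum $\widetilde X_j$ of its horizontal lift and $h_j\xi$, where $dh_j=-X_j\lrcorner F$ and $h_j(p)=0$. The function $\varphi(\xi,\widetilde X_1,\widetilde X_2)$ is constant and vanishes over $p$. The \emph{multi-moment map} $m=(\nu,z)$, with $z=\nu_3+i\mu$, is defined by $m(p)=0$ and
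\[
d\nu_j=\varphi(\xi,\widetilde X_j,\cdot)\quad(j=1,2),\qquad d\nu_3=\varphi(\widetilde X_1,\widetilde X_2,\cdot),\qquad d\mu=-\psi(\xi,\widetilde X_1,\widetilde X_2,\cdot).
\]
Using another basis of $\Lie t=\mathrm{Lie}(T)$ changes $m$ by an invertible linear map.

We use the following results of Madsen--Swann \cite[\S\S2.2 and 4]{MS}, valid for any torsion-free \gtwo--structure with an effective $T^3$--action and an invariant multi-moment map. Stabilisers are connected and have dimension at most 2. The map $m$ is a submersion along free orbits and induces a local homeomorphism from the orbit space to $\R^4$. The non-free orbits form a trivalent graph. An edge whose stabiliser has primitive generator $v$ is a straight segment in the direction $v\in\Lie t\simeq\Lambda^2\Lie t^\ast$, and the stabiliser acts on the normal $\C^2$ with weights $\pm1$. At a vertex the three outgoing vectors $v$ sum to zero, and any two of them form a basis of the lattice of the stabiliser.

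\begin{lemma}\label{lem:graph}
Let $(F,\varphi)$ be a solution of type $(s,\eps)$.
\begin{enumerate}
\item The map $m$ induces a homeomorphism $B/T^2\to\R^4$.
\item The graph $\Gamma(s,\eps)\subset\R^4$ depends only on $(s,\eps)$. It is the image under $(\nu,\nu_3)\mapsto(s\nu,s\eps\nu_3)$ of a fixed graph $\Gamma\subset\{\mu=0\}$ that projects injectively to the $\nu$-plane.
\item An equivariant diffeomorphism of $B$ that fixes all the $T^2$--fixed points acts trivially on $H^2(B)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $m$ is asymptotic to $m_\Cone$ it is proper, and a proper local homeomorphism from a connected space to $\R^4$ is a homeomorphism.

The symplectic form $\iota\varphi$ has positive area on each compact toric curve, so it induces the complex orientation there. This fixes the sign of one weight at each fixed point, and hence of all three, since they sum to zero. Thus $\nu$ maps the non-free orbits to the same embedded planar graph as does the moment map of a toric K\"ahler form in the class $s\kappa$. The values of $h=(h_1,h_2)$ at the fixed points are determined by $[F]$ and are proportional to $\eps$. They determine the stabilisers in $\Lie t$, and so the slope of $\nu_3$ along each edge. The graph is connected, and (ii) follows.

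For (iii), the map $H^2_{T^2}(B)\to H^2(B)$ is onto because $H^1(B)=0$. An equivariant class of degree 2 that vanishes at the fixed points vanishes on every orbit. By the Leray spectral sequence it comes from $H^2(B/T^2)=0$.
\end{proof}

Part (iii) applies to any isomorphism between solutions of the same type, since such a map acts on the finite set of vertices by a translation. The graph has $n$ unbounded edges, which we call \emph{legs}. As $s\to0$ the graph $\Gamma(s,\eps)$ converges to a union $\Gamma(0,\eps)$ of $n$ distinct rays from the origin.

\begin{definition}
A convex open set $O\subset\R^4$ is \emph{simple} if its intersection with the graph is contained in the union of one vertex and the three open edges at that vertex.
\end{definition}

\begin{lemma}\label{lem:simple}
Let $O$ be simple and put $U=m^{-1}(O)\subset B$.
\begin{enumerate}
\item The total space over $U$ is equivariantly trivial. It therefore has an infinite cyclic cover $\widetilde U=U\times\R$, with an action of $T^2\times\R$.
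\item Let $S\subset O$ be a $2$-dimensional ellipsoid in an affine hyperplane, disjoint from the graph. Then the Chern class of the $T$--bundle over $S$ is either zero or a primitive lattice vector.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $T'$ be the stabiliser of the vertex, so that $T=T'\times S^1$. All stabilisers over $O$ lie in $T'$. Hence the quotient by $T'$ is a principal circle bundle over the contractible set $O$, which proves (i).

For (ii), translate the hyperplane slightly so that it is transverse to the graph. The Chern class is the sum of $\pm v$ over the edges that meet the solid ellipsoid. The three outgoing vectors sum to zero, so the hyperplane meets at most two of the edges. The vectors $\pm v_1$ and $\pm v_1\pm v_2$ are primitive.
\end{proof}

\section{Deformation theory}\label{sec:deformation}

In this section we show that solutions deform uniquely as $\eps$ varies, including at $\eps=0$. We need the interval of existence to be locally uniform in a topology that does not see rates.

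\subsection{Linear analysis}

A \emph{weak solution} is a torsion-free pair $(F,\varphi)$ for which $\varphi-\varphi_\Cone$ and $rF$ tend to zero at infinity with all scale-invariant derivatives, in some equivariant chart. We measure the distance between weak solutions by $\|\varphi-\varphi'\|_{C^{10}_0}+\|F-F'\|_{C^{10}_{-1}}$.

The natural operators of a weak solution, acting on invariant forms, are elliptic operators on $B$ asymptotic to those of $\Cone\times\R$. They are Fredholm on weighted spaces away from a discrete set of indicial weights, and they depend continuously on the weak solution in operator norm \cite{LM}. We fix $a\in(-1,0)$ such that none of the weights below is indicial. Taking $a$ close to $0$, we can assume that any two given solutions have rate $a$.

Decaying harmonic functions and 1-forms vanish, by the Bochner formula and the maximum principle. Hence the Dirac operator
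\[
\slashed D(f,\gamma)=(d^\ast\gamma,\,df+\curl\gamma)
\]
is bounded below on $C^{k,\alpha}_a$. By duality, $\slashed D$ and the scalar Laplacian are surjective when defined on $C^{k,\alpha}_{a+1}$.

Radial integration on the end, combined with Hodge theory on a compact piece, gives a linear operator $\Kop$ on basic forms such that $d\Kop\beta=\beta$ whenever $\beta$ is exact on $B$. On $q$-forms it is bounded from $C^{k,\alpha}_{\lambda-1}$ to $C^{k,\alpha}_\lambda$ for all $\lambda>1-q$. Note that $H^5(B)=0=H^6(B)$.

\begin{lemma}\label{lem:green}
For every weak solution there is a bounded operator $\Gop$, from $4$-forms in $C^{3,\alpha}_a$ to $2$-forms in $C^{4,\alpha}_{a+1}$, such that $d{\ast}d\Gop\chi=d\chi$ and $d^\ast\Gop\chi=0$. Its norm is locally uniformly bounded on the space of weak solutions.
\end{lemma}

\begin{proof}
Choose compactly supported closed 4-forms $b_j$ that represent a basis of $H^4(B)$. The 5-forms $e_j=\vartheta\wedge b_j-\Kop(F\wedge b_j)$ are closed and $O(r^{-4})$. We claim that the operator
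\begin{equation}\label{eq:augmented}
(\sigma,t)\longmapsto\triangle\sigma+\textstyle\sum_j t_j\,{\ast}e_j
\end{equation}
maps onto the 2-forms in $C^{2,\alpha}_{a-1}$.

An element $\tau$ of the cokernel is harmonic and $O(r^{-5-a})$, so it is closed and coclosed by integration by parts. Write $\iota\tau=du$ with $u=O(r^{-4-a})$. Then $\tau+d(u\vartheta)$ is basic and closed. Integrating from infinity gives $\tau=\tau_c+d\beta$, with $\tau_c$ basic, closed and compactly supported and $\beta=O(r^{-4-a})$. The conditions $\int\tau\wedge e_j=0$ say that $[\tau_c]=0$ in $H^2_c(B)$. So we may take $\tau_c=0$, and another integration by parts gives $\tau=0$.

Being surjective, \eqref{eq:augmented} has a right inverse with locally uniform bound. Apply it to ${\ast}d\chi$. Taking $d^\ast$ of the resulting equation shows that $d^\ast\sigma$ is a decaying harmonic 1-form, so it vanishes. Then $\sum t_je_j$ is exact. Applying $\iota$ shows that $\sum t_jb_j$ is exact, so $t=0$. Up to sign, $\sigma$ is the required form.
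\end{proof}

\subsection{Paths of solutions}

A \emph{path} is a family of solutions $(F_\eps,\varphi_\eps)$ of type $(s,\eps)$, with $s$ fixed and $\eps$ in an interval, whose difference from any one member is continuous in $C^\infty_{a-1}\times C^\infty_a$.

\begin{prop}\label{prop:open}
Every weak solution has a neighbourhood $\mathcal U$ and a constant $t_0>0$ with the following property. Each solution in $\mathcal U$ of type $(s,\eps)$ and rate $a$ lies on a path defined on $[\eps-t_0,\eps+t_0]\cap[0,\infty)$.
\end{prop}

\begin{proof}
Let $(F,\varphi)$ be such a solution. Choose a closed 2-form $F_1\in C^\infty_{-2}$ in the class $2\pi c_1$. The differential associated with $F+tF_1$ is $d_t=d+tF_1\wedge\iota$. Since $c_1\cup\kappa=0$, the form $F_1\wedge\iota\varphi$ is exact on $B$. For a 2-form $\sigma\in C^{4,\alpha}_{a+1}$ put
\[
\rho=d_t\sigma-t\,\Kop(F_1\wedge\iota\varphi),\qquad\tilde\varphi=\varphi+\rho.
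\]
Then $d_t\tilde\varphi=0$ and $[\iota\tilde\varphi]=s\kappa$. Define a function $f$ and a 1-form $\gamma$ by $f\psi+\gamma\wedge\varphi=\ast(\tfrac73\pi_1\rho+2\pi_7\rho)$. The linearisation of $\Theta$ is $\ast(\tfrac43\pi_1+\pi_7-\pi_{27})$, so
\[
\chi:=(1-f)\,\Theta(\tilde\varphi)-\gamma\wedge\tilde\varphi=\psi-{\ast}\rho+O(|\rho|^2).
\]
Write
\[
\chi+t\,\Kop(F_1\wedge\iota\chi)=\psi-{\ast}d\sigma+E(t,\sigma).
\]
In $C^{3,\alpha}_a$ the error $E$ has norm at most $C(|t|+\|\sigma\|^2)$, and its Lipschitz constant in $\sigma$ is at most $C(|t|+\|\sigma\|)$. So for small $|t|$ the equation $\sigma=\Gop E(t,\sigma)$ has a solution of size $O(|t|)$, depending continuously on $t$. It satisfies $d\chi+t\,d\Kop(F_1\wedge\iota\chi)=0$. Applying $\iota$ shows that $\iota\chi$ is closed. Hence $F_1\wedge\iota\chi$ is an exact 5-form on $B$, and the equation becomes $d_t\chi=0$. Together with $d^\ast\sigma=0$ this is an elliptic system, which gives weighted bounds on all derivatives of $\sigma$.

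It remains to show that $\tilde\psi=\Theta(\tilde\varphi)$ is $d_t$-closed. We have
\[
(1-f)\,d_t\tilde\psi=df\wedge\tilde\psi+d_t\gamma\wedge\tilde\varphi.
\]
Since $\tilde\varphi$ is closed, the left-hand side has no component of type 7 with respect to $\tilde\varphi$ \cite[Proposition 1]{Bryant}. Hence $df+c_0\curl\gamma=0$ for a universal constant $c_0\neq0$, where $\curl$ is that of $\tilde\varphi$. By solving a scalar Poisson equation we can change $\gamma$ by an exact form to a coclosed form $\gamma'$ of rate $a$. Then $(f,c_0\gamma')$ is in the kernel of a small perturbation of $\slashed D$, so it vanishes. Thus $f=0$, $d_t\gamma=0$ and $d_t\tilde\psi=0$. All constants in this argument are uniform on a small neighbourhood $\mathcal U$.
\end{proof}

\begin{lemma}\label{lem:vanishing}
On a solution, let $\rho\in C^{1,\alpha}_a$ be a closed and coclosed $3$-form such that $\iota\rho$ is exact. Then $\rho=0$.
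\end{lemma}

\begin{proof}
The solution has a polynomial rate. So the decay of $\rho$ improves until we meet a leading term $\vartheta\wedge\rho_2+\rho_3$, with $\rho_2$ and $\rho_3$ homogeneous, closed and coclosed on $\Cone$. By Lemma \ref{lem:cone} the only candidate of rate greater than $-3$ is $\vartheta\wedge\rho_2$ with $\rho_2$ harmonic on $\Sigma$, and this is excluded because $\iota\rho$ is exact. Thus $\rho=\rho_3+O(r^{-3-\delta})$ for some $\delta>0$, with $\rho_3$ of rate $-3$.

Since $H^1(\Sigma)=0$, we can write $\iota\rho=d\beta$ with $\beta=O(r^{-2-\delta})$. The 3-forms $\rho+d(\vartheta\wedge\beta)$ and $\iota{\ast}\rho$ are basic and closed, hence exact because $H^3(B)=0$. They are asymptotic to $\rho_3$ and $\pm{\ast_\Cone}\rho_3$, so $\rho_3=0$ by Lemma \ref{lem:cone}(ii). It follows that $\rho=O(r^{-3-\delta})$ and $\rho=d\sigma$ with $\sigma=O(r^{-2})$. Integration by parts gives $\rho=0$.
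\end{proof}

\begin{prop}\label{prop:unique}
If two paths on the same interval are isomorphic at one value of $\eps$, then they are isomorphic at every value.
\end{prop}

\begin{proof}
Isomorphisms are isometries that fix $p$, so the set of good values of $\eps$ is closed. To see that it is open, assume that the paths $(F_\eps,\varphi_\eps)$ and $(F'_\eps,\varphi'_\eps)$ are equal at $\eps_0$. Take $\eps$ near $\eps_0$ and drop it from the notation. After the gauge transformation given by $\Kop(F-F')$ we have $F'=F$, and $\varphi'-\varphi$ is small in $C^\infty_a$.

The operator $(f,W)\mapsto\pi_{1\oplus7}({\ast}d(f\varphi)+\mathcal L_W\varphi)$ can be identified with $\slashed D$ \cite[\S6.1]{FHN3}. By the Implicit Function Theorem there are small invariant $f$ and $W$ of rate $a+1$ such that, for $\rho=\exp(W)^\ast\varphi'-\varphi$, the form $\rho+{\ast}d(f\varphi)$ has type 27. Its wedge product with $\varphi$ therefore vanishes. Differentiating this identity and using $d\rho=0=d\varphi$ gives $\triangle f=0$. A harmonic function of sublinear growth on a complete Ricci-flat manifold is constant, so $\rho$ has type 27.

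The torsion-free condition now gives $\|d^\ast\rho\|_{C^{0,\alpha}_{a-1}}\leq C\|\rho\|^2_{C^{1,\alpha}_a}$. By Lemma \ref{lem:vanishing} and Fredholm theory, at $\eps_0$ the $C^{1,\alpha}_a$--norm of any 3-form $\rho$ is controlled by $d\rho$, $d^\ast\rho$ and the integrals of $\iota\rho$ over finitely many 2-cycles. This estimate persists for nearby $\eps$. In our case $\rho$ is closed and $\iota\rho$ is exact, so $\|\rho\|\leq C\|\rho\|^2$. Hence $\rho=0$.
\end{proof}

\part{A priori estimates}\label{part2}

In this part we prove that the solutions of type $(s,\eps)$, with $s$ fixed and $\eps$ bounded, form a precompact set of weak solutions. We treat first the interior and then the end.

\section{The interior estimate}\label{sec:interior}

\subsection{Limit spaces}

Consider a pointed sequence $(M_i,x_i)$ in which each $M_i$ is a rescaling of a total space or of one of the covers $\widetilde U$. Suppose that the balls $B(x_i,R_i)$ have compact closure, that $R_i\to R\in(1,\infty]$, and that $\Vol B(x_i,1)$ is bounded below. We call a pointed Gromov--Hausdorff limit $Z$ of these balls a \emph{limit space}.

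The following facts are due to Anderson, Cheeger--Colding and Cheeger--Naber \cite{Anderson,CC1,CC2,CN}. The convergence is smooth on a connected dense open set $Z_\reg$, which therefore inherits a torsion-free \gtwo--structure. The singular set has codimension at least 4. Tangent cones of $Z$ are metric cones and are again limit spaces. Each regular point is joined to almost every other point by a minimising geodesic in $Z_\reg$. If $Z$ is complete, its isometry group is a Lie group.

\begin{lemma}\label{lem:clairaut}
Let $X$ be a Killing field on $M_i$ or on $Z_\reg$. If $A\subset B(x,R)$ has volume at least $v$, then $|X(x)|\leq C(R,v)\sup_A|X|$.
\end{lemma}

\begin{proof}
The inner product of $X$ with the tangent vector of a geodesic is constant. By volume comparison, the directions at $x$ of minimising geodesics to $A$ form a subset of the unit sphere whose measure is bounded below. Such a set contains a direction making a definite angle with the hyperplane $X(x)^\perp$.
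\end{proof}

Fix a ball in $Z_\reg$ and give $\Lie t$ the $L^2$ inner product of the corresponding ball in $M_i$. We call this the \emph{normalised} inner product. By the lemma, orthonormal bases of $\Lie t$ are locally uniformly bounded as vector fields. After passing to a subsequence, $\Lie t$ thus converges to a 3-dimensional abelian algebra $\Lie a$ of Killing fields, which preserve $\varphi$ and generate isometries of $Z$. We have $\varphi|_{\Lambda^3\Lie a}=0$. Composed with suitable affine maps, the multi-moment maps converge locally uniformly to a multi-moment map for $\Lie a$.

Commuting Killing fields that are linearly independent over $\R$ are pointwise independent on a dense open set. Indeed, if $X=\sum f_jX_j$ with the $X_j$ pointwise independent, then the $f_j$ are invariant and the symmetric product $\sum df_j\cdot X_j^\flat$ vanishes, so the $f_j$ are constant.

Let $y\in Z_\reg$ be a point where the fields in $\Lie a$ are independent, and let $y_i\to y$. Near $y$ the multi-moment maps are submersions and converge smoothly, and by Lemma \ref{lem:graph}(i) each of their fibres is a single orbit. This has the following consequence.
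\begin{equation}\label{eq:free}
\parbox{0.85\textwidth}{A group element that moves $y_i$ a small distance is the exponential of a unique element of $\Lie t$ of small normalised length.}
\end{equation}

Finally, suppose that $Z=\R^k\times\Cone(Y)$ is a cone, with $k$ maximal. Then isometries preserve the splitting and the \emph{spine} $\R^k\times\{0\}$. In particular, a bounded Killing field that generates isometries of $Z$ is a translation.

\subsection{Regularity over simple sets}

\begin{prop}\label{prop:interior}
Consider any rescaling of the total space of a solution. Suppose that $m(B(x,4))$ lies in a simple set, that the circle fibres meeting $B(x,4)$ have length at most $\ell$, and that $\Vol B(y,1)\geq v\ell$ for all $y\in B(x,2)$. Then over $B(x,1)$ the fibres have length at least $\ell/C$, the curvature is bounded by $C$, and the injectivity radius of $\widetilde U$ is at least $1/C$. The constant $C$ depends only on $v$.
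\end{prop}

\begin{proof}
Normalise $\xi$ to have period $\ell$, so that $|\xi|\leq1$ on $B(x,4)$. Let $\tilde y\in\widetilde U$ be a lift of $y\in B(x,2)$. Flowing along $\xi$ for time at most $1/|\xi(y)|$ moves $\tilde y$ by at most 1. So over every point in the projection of $B(y,1)$ to $B$, the ball $B(\tilde y,2)$ contains a flow segment of duration $2/|\xi(y)|$. Therefore
\[
\Vol B(\tilde y,2)\geq 2v/|\xi(y)|.
\]
This shows that $\widetilde U$ is noncollapsed. By Bishop's inequality it also shows that $|\xi|\geq1/C$ on $B(x,2)$.

Suppose that the remaining bounds fail along a sequence. Then a limit space of the covers has a singular point. Taking iterated tangent cones, we find a singular limit space $Z=\R^k\times\Cone(Y)$ with $Y$ smooth and $k\leq3$. The fields $\xi$ converge to a nonzero bounded element of $\Lie a$, which is a translation, so $k\geq1$. By Obata's theorem $\Cone(Y)$ has no parallel vector field. The spine is therefore closed under the cross product, and so $k=1$ or $k=3$.

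\emph{The case $k=3$.} Here $Z=\R^3\times\C^2/G$ with $1\neq G\subset\mathrm{SU}(2)$, and the spine is associative. The elements of $\Lie a$ that vanish on the spine lie in $\Lie{su}(2)$, so they span at most a line. The restriction of $\Lie a$ to the spine has dimension at most 2, because $\varphi|_{\Lambda^3\Lie a}=0$. Hence both bounds are attained. After blowing up at a generic point of the spine, $\Lie a$ is spanned by two translations $\partial_{x_1},\partial_{x_2}$ and a rotation $K\in\Lie{su}(2)$. Since $G$ commutes with $K$, it is cyclic of some order $q\geq2$.

Up to a linear map, the multi-moment map of $Z$ consists of $x_3$ and the hyperk\"ahler moment map of $K$. It exhibits $\{0\}\times S^3/G$ as a circle bundle of degree $\pm q$ over a sphere $S$ in a hyperplane. Near this lens space, its restriction to the slice $\{x_1=x_2=0\}$ is a proper submersion.

By smooth convergence, for large $i$ the cover $\widetilde U_i$ contains a circle bundle of degree $\pm q$ over $S$ whose fibres lie in free orbits. Let $v_i$ be the lattice vector represented by a fibre. It is computed by integrating the $\Lie t$--valued connection form, so it converges to a nonzero multiple of $K$. In particular $v_i\neq0$. By naturality of the homotopy sequence, the Chern class of the $T$--bundle over $S$ is $\pm qv_i$. In the original coordinates $S$ is an ellipsoid in the simple set, and this contradicts Lemma \ref{lem:simple}(ii).

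\emph{The case $k=1$.} Here $\Cone(Y)$ is a Calabi--Yau cone $(\omega,\Omega)$ and $\Lie a=\R\xi\oplus\Lie a'$, where $\Lie a'$ acts on $Y$. The closure of $\exp\Lie a'$ is a torus preserving $\omega$ and $\Omega$. The values of these forms on its generators are constant and homogeneous of positive degree, so they vanish. Since $\Omega$ is nonzero on Lagrangian planes, the torus has dimension 2. Together with the Reeb field it makes $\Cone(Y)$ toric. Its graph in the plane of the moment map consists of at least three distinct rays, one for each edge of its polygon.

By \eqref{eq:free}, the rank 2 lattices $\ker(\exp\colon\Lie t\to T^2\times\R)$ converge to the lattice of $\exp\Lie a'$. So, after composing with automorphisms of $T^2$, the $T^2$--actions converge smoothly on compact subsets of $Z_\reg$. Nearby actions of a compact group are conjugate \cite{GK}. Hence each ray is a limit of points on an edge with the same stabiliser.

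In the plane of the moment map, the available edges lie in a tripod whose three primitive directions sum to zero and generate the lattice. Two non-parallel rays determine these directions up to finitely many choices, and they force the vertex of the tripod to converge to the origin. Thus there are exactly three rays, and the polygon is a unimodular triangle. So $\Cone(Y)$ is $\C^3$ as a toric variety. Its three coordinates are homogeneous harmonic functions. Their degrees are at least 1 and sum to 3, the degree of $\Omega$. So all degrees equal 1, and $Y$ is the round sphere by Obata's theorem. This contradicts the fact that $Z$ is singular.
\end{proof}

\section{Collapsed limits}\label{sec:collapse}

In this section we study sequences of solutions whose ends are assumed to be under uniform control, and we identify their limits when $\eps\to0$.

\subsection{Convergence}

Fix an integer $k\geq12$; the arguments work for any such $k$. For $m=(\nu,z)$ write $|m|=\max\{|\nu|^{1/2},|z|^{1/3}\}$.

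\begin{definition}
Given a solution and $R>0$, rescale lengths by $1/R$ and use the orthogonal gauge. The \emph{deviation} $\delta(R)$ is the infimum, over equivariant embeddings of $\{\tfrac14\leq r\leq4\}\subset\Cone$ into $B$, of the $C^k$--distance between $(F,\varphi,h,m)$ and $(0,\varphi_\Cone,0,m_\Cone)$.
\end{definition}

For each solution, $\delta(R)\to0$ as $R\to\infty$. By elliptic regularity, deviations tending to zero give smooth convergence modulo diffeomorphisms. An equivariant isometry of an annulus in $\Cone$ that preserves $m_\Cone$ is an element of $T^2$. Since $m$ identifies $B/T^2$ with $\R^4$, embeddings of small deviation at neighbouring scales therefore agree up to an element of $T^2$ and a small error. They can be patched together with cutoff functions to give an equivariant chart of small deviation over any range of scales.

In the rest of this section we consider solutions of types $(s_i,\eps_i)\to(s,\eps)$ such that
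\begin{equation}\label{eq:controlled}
s_i\leq1,\qquad\eps_i\leq1,\qquad\delta_i(R)\leq\delta_0\ \text{ for all }R\geq2.
\end{equation}
Here $\delta_0>0$ is a small constant, which will be decreased finitely many times.

\begin{lemma}\label{lem:limit}
Put $V=\R^4$ if $s>0$ and $V=\R^4\setminus\{0\}$ if $s=0$. A subsequence converges smoothly and equivariantly, over compact subsets of $V$, to a torsion-free pair on a $6$-manifold $Y$. The limit of $m$ is a homeomorphism $Y/T^2\to V$, and the graph of $Y$ is $\Gamma(s,\eps)\cap V$.
\end{lemma}

\begin{proof}
In the total space, the hypersurface $\{r=4\}$ of the chart at scale 2 bounds a compact region and has mean curvature at least 1. Since the metric is Ricci-flat, every point of this region is within distance 6 of the boundary. So the regions $\{|m|\leq R\}$ have uniformly bounded diameter.

Let $\ell\leq2\pi$ be the length of the circle at infinity. All fibres have length at most $\ell$, and the annulus at scale 2 has volume at least $\ell/C$. By the Bishop--Gromov inequality, $\Vol B(y,\varrho)\geq\varrho^7\ell/C(R)$ for $\varrho\leq1$ and $|m(y)|\leq R$. The functions $|\widetilde X_j|^2$ are subharmonic and bounded on the annuli, so they are bounded on $\{|m|\leq R\}$. Hence $m$ is uniformly Lipschitz there.

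Each point of $V$ is the centre of a ball that is simple for $\Gamma(s_i,\eps_i)$ for all large $i$. So Proposition \ref{prop:interior} applies, at a uniform scale, over compact subsets of $V$. It bounds the geometry of $B$ and all derivatives of $F$, $\varphi$, $h$, $m$ and $X_j$. The Cheeger--Gromov compactness theorem gives a limit, and the convergence can be made equivariant by \cite{GK}. The limit map $Y/T^2\to V$ is a proper local homeomorphism from a connected space to a simply connected one, hence a homeomorphism.
\end{proof}

\begin{lemma}\label{lem:parallel}
If $\eps=0$, then in the limit $\xi$ is parallel and has unit length. Thus $F=0$, $h=0$ and $\varphi=\vartheta\wedge\omega+\Real\Omega$ for a Calabi--Yau structure $(\omega,\Omega)$ on $Y$.
\end{lemma}

\begin{proof}
On each solution put $\gamma=\xi^\flat$. Since $\xi$ preserves $\varphi$, the 2-form
\[
d\gamma=d|\xi|^2\wedge\vartheta+|\xi|^2F
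\]
has type 14, and it is therefore coclosed. In a chart of small deviation on the end, let $y_j$ be the supremum of $r|d\gamma|$ over $\{L^j\leq r\leq L^{j+1}\}$, for $j\geq1$. We claim that if $L$ is large and $\delta_0$ is small, then
\begin{equation}\label{eq:three}
y_j\leq\tfrac13\big(L^{-5/2}y_{j-1}+y_{j+1}\big)+C\eps_iL^{-j}\qquad(j\geq2).
\end{equation}

On the exact cone, consider a closed and coclosed 1-form together with an exact and coclosed 2-form. By Lemma \ref{lem:cone}(ii), their expansions involve only rates $\leq-5$ and $\geq0$. For such a pair $y_j\leq C(L^{-4}y_{j-1}+L^{-1}y_{j+1})$. Fix $L$ so that this gives \eqref{eq:three} with $\tfrac14$ in place of $\tfrac13$ and without the last term. If the claim failed as $\delta_0\to0$ and $C\to\infty$, we could rescale $d\gamma$, divide by $y_j$ and pass to a limit on the cone. The limiting 2-form would be exact, because the periods of $F$ on $\Sigma$ are $O(\eps_i)$. This contradicts the choice of $L$.

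The sequence $y_j$ is bounded, so \eqref{eq:three} and the discrete maximum principle give
\[
|d\gamma|\leq C(r^{-7/2}+\eps_ir^{-2}),\qquad 1-|\xi|^2\leq C(r^{-5/2}+\eps_ir^{-1}).
\]
The second estimate follows from the first by integrating from infinity. Since $d\gamma$ has type 14, on each solution
\[
\int_{r\leq R}|d\gamma|^2=\pm\int_{r=R}\gamma\wedge d\gamma\wedge\varphi,
\]
where $\{r\leq R\}$ includes the whole interior.

Now let $i\to\infty$ in the right-hand side. On $\{r=R\}$ the limit of $F$ equals $d\beta$ with $\beta=O(R^{-5/2})$. The form $\vartheta-\beta$ is closed there, so we can replace the first factor $\gamma$ by $\gamma-\vartheta+\beta=O(R^{-5/2})$ without changing the integral. The limit is therefore $O(R^{-5/2}R^{-7/2}R^5)=O(R^{-1})$. Letting $R\to\infty$ gives $d\gamma=0$ on $Y$, and then $|\xi|=1$. Finally, $h$ is constant. It vanishes because its component along the stabiliser of each leg is $O(\eps_i)$ on that leg.
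\end{proof}

\subsection{Rigidity}

When $s=0$ we know nothing about the metric completion of $Y$ at the origin. The next result does not require such information.

\begin{prop}\label{prop:rigid}
Suppose that $\eps=0$. Let $(Y_0,\omega_0,\Omega_0)$ be $\Cone\setminus\{0\}$ if $s=0$, and $B$ with its AC Calabi--Yau structure in the class $s\kappa$ if $s>0$. If $\delta_0$ is small, there is an equivariant isomorphism $Y\to Y_0$ that preserves $m$.
\end{prop}

\begin{proof}
The function $z$ is holomorphic on $Y$. The graph divides the plane $\{z=0\}$ into \emph{chambers}, whose preimages are divisors. Put $D_R=\{|m|<R\}\subset Y$.

A \emph{comparison pair} on an invariant open subset of $Y$ consists of an equivariant local biholomorphism $\Phi$ to $Y_0$ and an invariant function $f$. We require that $\Phi$ preserve $z$ and the chambers, and that
\[
\Phi^\ast\omega_0=\omega+dd^cf,\qquad\Phi^\ast\nu_j=\nu_j-d^cf(X_j).
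\]
Since $dz=\Omega(X_1,X_2,\cdot)$, we then have $\Phi^\ast\Omega_0=\Omega$, and so
\begin{equation}\label{eq:MA}
(\omega+dd^cf)^3=\omega^3.
\end{equation}

\emph{Step 1: construction of comparison pairs.} By the holomorphic slice theorem, a neighbourhood of any orbit in $Y$ embeds equivariantly in a toric chart $(\C^\ast)^2\times\C$, $\C^\ast\times\C^2$ or $\C^3$. Multiplying one coordinate by an invariant unit makes the embedding preserve $z$. The weights of the chart, and the chamber belonging to each coordinate hyperplane, are determined by the graph. Since $Y$ and $Y_0$ have the same graph, $\Phi$ exists locally. So does $f$, by the $dd^c$-lemma. Indeed, the constants in the moment map condition vanish in the directions of the stabiliser because the graphs agree, and the other constants can be adjusted by adding logarithms of the $\C^\ast$--coordinates.

Two local choices of $\Phi$ differ by the action of a holomorphic function of $z$ with values in the complexified torus. For given $\Phi$, two choices of $f$ differ by a harmonic function of $z$. Hence germs of comparison pairs continue uniquely along paths in the fibres of $z\colon D_R/T^2\to\C$. These fibres are discs, except that the central one is punctured when $s=0$. There is no monodromy around the puncture, since there is none in nearby fibres. So a pair defined near a section $\{\nu=\nu^0\}$, with $\nu^0$ in a chamber, extends to $D_R$. Near such a section the action is free, and finding a pair amounts to solving a $\bar\partial$-equation and a Poisson equation on the $z$-disc.

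\emph{Step 2: the maximum principle.} We claim that for a pair on $D_R$ and for $R'<R$, the oscillation of $f$ on $D_{R'}$ is at most its oscillation on $\{|m|=R'\}$. By \eqref{eq:MA}, $f$ solves the linear elliptic equation
\[
dd^cf\wedge\big(\omega^2+\omega\wedge\Phi^\ast\omega_0+\Phi^\ast\omega_0^2\big)=0.
\]
This proves the claim if $s>0$. The function $\log|z|$ solves the same equation on $\{z\neq0\}$. So if $s=0$ it suffices to show that $f=o(\log|z|)$ as $z\to0$, uniformly on $D_{R'}$.

The maximum principle on the fibres $z\neq0$ shows that $\Phi(D_{R'})$ is bounded in $\Cone$. Let $w$ be a Laurent monomial on $\Cone$ that is not invariant under $X_1$. The functions $z^lw^{\pm1}$ are regular for large $l$, so $\big|\log|w\circ\Phi|\big|\leq C\big|\log|z|\big|$ for small $z$. Now $\log|w\circ\Phi|$ changes at a constant nonzero rate along the flow of $JX_1$, and this flow preserves $z$. Hence, for any $\eta<R'$, each flow line with small $z\neq0$ leaves $D_\eta$ within time $C\big|\log|z|\big|$.

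Let $u_\Cone$ be the homogeneous K\"ahler potential of $\Cone$ and put $u=\Phi^\ast u_\Cone-f$. The derivative of $u$ along the flow is $\pm\nu_1$, and $u$ is bounded on the compact set $\{\eta\leq|m|\leq R'\}$. Therefore $|u|\leq C_\eta+C\eta^2\big|\log|z|\big|$. Since $\eta$ is arbitrary and $\Phi^\ast u_\Cone$ is bounded, the claim follows.

\emph{Step 3: smallness at large scales.} Let $e(R)$ be the infimum of $R^{-2}\osc_{D_R}f$ over comparison pairs on $D_R$. We claim that $e(R)$ is as small as we wish if $\delta_0$ is small and $R$ is large. Take a sequence of limits $Y$ with $\delta_0\to0$ and $R\to\infty$, and rescale so that $R=1$. Then both $Y$ and $Y_0$ converge to $\Cone$, smoothly away from the vertex. In Step 1, applied on $D_2$, the local pairs and the solutions on the disc can be chosen to converge to the trivial ones. Every point of $\{|m|=1\}$ is reached from the section through a bounded number of local charts away from the vertex. So $f\to0$ on $\{|m|=1\}$, and Step 2 gives the claim.

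\emph{Step 4: improvement.} We claim that there is $\theta\in(0,1)$ such that $e(\theta R)\leq\frac12e(R)$ whenever $\delta_0$ and $e(R)$ are small and $R$ is large. Take a sequence as in Step 3, with pairs $(\Phi_i,f_i)$ on $D_1$ satisfying $0\leq f_i\leq d_i$ and $d_i\to0$. By Savin's theorem \cite{Savin}, a solution of \eqref{eq:MA} that is sufficiently small in $C^0$ on a ball of bounded geometry is small in $C^{2,\alpha}$ on a smaller ball. Schauder estimates then bound all derivatives of $f_i/d_i$ away from the vertex. So a subsequence of $f_i/d_i$ converges to an invariant harmonic function on $D_1\subset\Cone\setminus\{0\}$ with values in $[0,1]$. By Lemma \ref{lem:cone}(i), this limit equals
\[
b_0+b\cdot\nu+O(r^{2+\alpha})
\]
for some $\alpha>0$, with constants that depend only on $\Cone$.

Let $\Psi_t$ be the flow on $Y_0$ of the vector field $W$ defined by $W\lrcorner\omega_0=-d^c(b\cdot\nu)$. This flow lies in the complexified torus. So $\Psi_{d_i}\circ\Phi_i$ and
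\[
f_i'=f_i-\Phi_i^\ast\int_0^{d_i}\Psi_t^\ast(b\cdot\nu)\,dt
\]
form another comparison pair. On $\{|m|=\theta\}$ we have $f_i'=f_i-d_i\,b\cdot\nu+O(d_i^2)$. By Step 2,
\[
\theta^{-2}\osc_{D_\theta}f_i'\leq(C\theta^\alpha+o(1))\,d_i.
\]
Choosing $\theta$ with $C\theta^\alpha\leq\frac14$ proves the claim.

Iterating Step 4 from arbitrarily large scales shows that $e(R)=0$ for all large $R$. So on $D_R$ there are pairs with $f\to0$ uniformly, and hence smoothly by Savin's theorem. The maps $\Phi$ subconverge to an equivariant local isomorphism that preserves $m$. By Lemma \ref{lem:limit} it is a bijection onto $\{|m|<R\}\subset Y_0$. Now let $R\to\infty$.
\end{proof}

\section{Existence and uniqueness}\label{sec:main}

We can now remove the assumption \eqref{eq:controlled} on the ends and complete the continuity argument.

\begin{prop}\label{prop:end}
As $R\to\infty$, the deviation $\delta(R)$ tends to zero uniformly over all solutions of type $(s,\eps)$ with $s\leq1$ and $\eps\leq1$.
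\end{prop}

\begin{proof}
Otherwise there are $\delta\in(0,\delta_0]$, a sequence of solutions and radii $R_i\to\infty$ such that $\delta_i(R_i)>\delta$ and $\delta_i(R)\leq\delta$ for all $R\geq2R_i$. Rescale lengths by $1/R_i$. The new sequence satisfies \eqref{eq:controlled}, and its types tend to $(0,0)$. By Lemmas \ref{lem:limit} and \ref{lem:parallel} and Proposition \ref{prop:rigid}, a subsequence of $(F,\varphi,h,m)$ converges smoothly to $(0,\varphi_\Cone,0,m_\Cone)$ on $\Cone\setminus\{0\}$. This contradicts $\delta_i(R_i)>\delta$.
\end{proof}

\begin{corollary}\label{cor:compact}
Fix $s\in(0,1]$. Every sequence of solutions of type $(s,\eps_i)$ with $\eps_i\in[0,1]$ has a subsequence that converges to a weak solution, modulo gauge transformations and equivariant diffeomorphisms acting trivially on $H^2(B)$.
\end{corollary}

\begin{proof}
By Proposition \ref{prop:end}, after a fixed rescaling Lemma \ref{lem:limit} applies with $V=\R^4$. Since $k$ is arbitrary, the limit is a weak solution. Use the Cheeger--Gromov diffeomorphisms on $\{|m|\leq R_i\}$, with $R_i\to\infty$ slowly, and patch them to charts of small deviation outside. This gives convergence in the scale-invariant norms. The diffeomorphisms respect the vertices of the graph, so Lemma \ref{lem:graph}(iii) applies.
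\end{proof}

\begin{proof}[Proof of Theorem \ref{mthm:main}]
By scaling it suffices to consider types $(s,\eps)$ with $s\leq1$ and $\eps\leq1$. Fix $s$. By Corollary \ref{cor:compact}, the constant $t_0$ in Proposition \ref{prop:open} can be chosen independently of the solution. Hence every solution lies on a path defined on all of $[0,1]$.

The AC Calabi--Yau structure in the class $s\kappa$ is a solution of type $(s,0)$. The path through it gives existence and the collapsed limit. By Lemma \ref{lem:parallel} and Proposition \ref{prop:rigid}, applied to a rescaled constant sequence, every solution of type $(s,0)$ is isomorphic to this one. So any two solutions of type $(s,\eps)$ lie on paths that are isomorphic at $0$, and they are isomorphic by Proposition \ref{prop:unique}. Since $B$ is simply connected, an isomorphism lifts to a bundle automorphism of $M$. The lift is $T$--equivariant because the isomorphism fixes $p$.

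Suppose that $c_1\neq0$. After passing to a finite cover we may assume that $M$ is simply connected. If the holonomy is not \gtwo, there is a parallel unit vector field $W$. The field $[\xi,W]$ is parallel and decays, so it vanishes. The cone $\Cone$ has no parallel vector field, so for one choice of sign $|W\pm\xi|$ tends to zero on a sequence of large spheres. This function is subharmonic, so $\xi=\mp W$ is parallel. Then $F=0$ in the orthogonal gauge, which contradicts $c_1\neq0$.
\end{proof}

Finally we compare our asymptotic condition with that of \cite[\S6.2]{FHN3}. There the model is a closed \gtwo--structure $\varphi'_{\mathrm{BC}}=\varphi_\Cone+O(r^{-1})$ with torsion $O(r^{-3})$, and convergence to it is required at some rate less than $-1$.

\begin{prop}\label{prop:rate}
For every solution with $\eps>0$ there is a chart at infinity in which $\varphi-\varphi'_{\mathrm{BC}}\in C^\infty_\lambda$ for all $\lambda>-2$.
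\end{prop}

\begin{proof}
Add to $\varphi'_{\mathrm{BC}}$ a closed invariant 3-form pulled back from $N$, so that the sum is cohomologous to $\varphi$ on the end. The added form is $O(r^{-2})$. By radial integration, the difference between this sum and $\varphi$ has a primitive of rate $a+1$. Cutting off the primitive far out, and increasing $a$ slightly, we obtain a closed \gtwo--structure $\varphi_1=\varphi'_{\mathrm{BC}}+O(r^{-2})$ on $M$ that is arbitrarily close to $\varphi$ in $C^\infty_a$.

The gauge fixing in the proof of Proposition \ref{prop:unique} applies to $\varphi_1$. Indeed, the equation $\triangle f=0$ used only that the structures are closed, and the kernel of the surjective operator $\triangle$ at rate $a+1$ still consists of constants after a small perturbation. So we may assume that $\rho=\varphi-\varphi_1$ has type 27 with respect to $\varphi_1$. Then $d\rho=0$, and if $\rho$ has rate $\lambda$ then $d^\ast\rho$ has rate $\max\{-3,2\lambda-1\}$. By Lemma \ref{lem:cone} there are no invariant homogeneous leading terms with rate in $(-2,0)$. Iterating gives the result.
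\end{proof}

\part{The conical limit and classification}\label{part3}

\section{The large circle limit}\label{sec:large}

In this section we prove Theorem \ref{mthm:large}. By scaling, we study the solutions $M_s=(M,\varphi_s)$ of type $(s,1)$ as $s=\eps^{-2}\to0$. The graph of $M_s$ is $s\Gamma$. The danger is that the metric on the torus orbits degenerates at small scales, so that distinct edges come together. We exclude this with the following lemma.

\begin{lemma}\label{lem:isolated}
Let $Z$ be a complete limit space, and let $\Lie b$ be a $3$-dimensional abelian algebra of Killing fields that generate isometries of $Z$ preserving $\varphi$. Let $S\subset Z$ be connected. Suppose that one of the following holds:
\begin{enumerate}
\item $\Lie b$ has an invariant multi-moment map that is constant on $S$;
\item a $2$-dimensional subalgebra of $\Lie b$ fixes $S$ pointwise.
\end{enumerate}
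Then every continuous $\Lie b$--invariant function on $Z$ is constant on $S$.
\end{lemma}

\begin{proof}
We may assume that $S$ is invariant. Let $x\in S$ and write $\Lie b=\Lie c\oplus\Lie b_x$, where $\Lie b_x$ is the stabiliser of $x$. We first describe the limit of $\Lie b$ on a tangent cone at $x$. Elements of $\Lie c$ are bounded near $x$ by Lemma \ref{lem:clairaut}. They move $x$ with positive speed, because $t\mapsto d(x,\exp(tX)x)$ is subadditive. So $\Lie c$ converges to a space of translations of the same dimension. After normalisation, $\Lie b_x$ converges to a space of \emph{rotations}, by which we mean Killing fields that fix the vertex.

It suffices to show that near $x$ the set $S$ lies in the local orbit of $x$. Suppose not. Using the group action, we find points $x_j\to x$ in $S$, different from $x$, for which $x$ is a closest point of the local orbit. Blow up at the scales $d(x,x_j)$. We obtain a cone $Z_1$, an algebra $\Lie b_1$ spanned by translations and rotations, and a point $y\neq0$ orthogonal to the linear subspace $P$ spanned by the translations. The ray through $y$ again satisfies (i) or (ii), since the components of the multi-moment map are homogeneous and rotations commute with dilations.

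Now blow up at $y$. We obtain a cone $Z_2$ with an algebra $\Lie b_2$, again spanned by translations and rotations. The $\Lie b_1$--invariant function $d(P,\cdot)$ converges to a $\Lie b_2$--invariant linear coordinate. Its gradient $e$ is a translation that commutes with $\Lie b_2$ and is orthogonal to it. So $\R e\oplus\Lie b_2$ is a 4-dimensional abelian algebra preserving $\varphi$, and the values of $\varphi$ and $\psi$ on its elements are constant.

These constants vanish. In case (i) we have $\varphi|_{\Lambda^3\Lie b_2}=0$, and the other constants are the derivatives along $e$ of the multi-moment map, which is constant along the limit of the ray. In case (ii) two of the four generators are rotations, so each constant is homogeneous of positive degree. At a generic point we therefore have a 4-plane on which both $\varphi$ and $\psi$ vanish. This is impossible, since a 4-plane on which $\varphi$ vanishes is coassociative.
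\end{proof}

Assume from now on that $c_1\neq0$. Then $c_1$ is nonzero in $H^2(\Sigma;\R)$. Otherwise the term involving $\eps_i$ would be absent from \eqref{eq:three}, and the proof of Lemma \ref{lem:parallel} would make $\xi$ parallel on $M_s$. The Gysin sequence now gives $b_1(N)=0$ and $b_2(N)=n-4$. It follows that \emph{the stabilisers of the legs generate $T$}. Indeed, if they lay in a 2-torus $T'$, then $N/T'$ would be a principal circle bundle over $N/T\simeq S^3$, and $b_1(N)$ would be positive.

Lift $p$ to a point of $M$, still denoted by $p$. The \emph{core} of $M_s$ is the preimage of the union of the compact edges. It is connected and contains the orbit $T\cdot p$. Let $r_s$ be its diameter in $M_s$. By Proposition \ref{prop:end} and the proof of Lemma \ref{lem:limit}, there is a constant $R_0\geq1$ with $r_s\leq R_0$ for all $s\leq1$, and balls of bounded radius at bounded distance from $p$ are uniformly noncollapsed. For $v\in\Lie t$ write $X_v$ for the corresponding vector field. Fix a norm on $\Lie t$, and put $\|m\|=|(\nu,\nu_3)|^{1/3}+|\mu|^{1/4}$.

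\begin{prop}\label{prop:neck}
There is a constant $C$ such that the following hold for all $s\in(0,1]$ and $r\in[r_s,R_0]$.
\begin{enumerate}
\item $C^{-1}r|v|\leq\sup_{B(p,r)}|X_v|\leq Cr|v|$ for all $v\in\Lie t$.
\item If $d(x,T\cdot p)=r$, then $C^{-1}r\leq\|m(x)\|\leq Cr$.
\item $C^{-1}s^{1/3}\leq r_s\leq Cs^{1/3}$.
\item $|\Rm|\leq C\,(d(p,\cdot)+s^{1/3})^{-2}$ on $B(p,R_0)$.
\end{enumerate}
\end{prop}

\begin{proof}
In (i)--(iii) we argue by contradiction. Take a sequence of counterexamples, rescale so that $r=1$, and pass to a limit space $Z$. The actions of $T$ converge to the action of an abelian Lie group $G$ that preserves $\varphi$. This group is compact, because the orbit of $p$ is bounded, and its Lie algebra contains $\Lie a$.

For the upper bound in (i) it suffices to treat the primitive generator $v$ of the stabiliser of a leg. Suppose that $\lambda_i=\sup_{B(p,1)}|X_v|\to\infty$. Let $H\subset G$ be the limit of the circles $\exp(\R v)$. It contains the flow of $X=\lim X_v/\lambda_i$, and $X\neq0$ by Lemma \ref{lem:clairaut}.

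We claim that $\dim H\geq2$. This is clear if the flow of $X$ is not periodic. If it has period $\tau$, then \eqref{eq:free} gives $\exp(\tau v/\lambda_i)=\exp(b_i)$ with $b_i\to0$ in the normalised norm. The vector $b_i$ is not a multiple of $v$, since $\exp(tv)\neq1$ for $0<t<2\pi$. So its component $b_i'$ orthogonal to $v$ is nonzero, tends to zero and satisfies $\exp(b'_i)\in\exp(\R v)$. The powers of $\exp(b_i')$ converge to a second 1-parameter subgroup of $H$, which proves the claim.

The leg gives a path of points fixed by $\exp(\R v)$ that runs from the core to $\partial B(p,10)$. Its limit is a connected set fixed by $H$ on which $d(G\cdot p,\cdot)$ is not constant. This contradicts Lemma \ref{lem:isolated}(ii), applied to a suitable subalgebra of $\mathrm{Lie}(G)$.

Thus the actions converge to an action of $T$ on $Z$. If the lower bound in (i) failed, this action would have a kernel of positive dimension, and so $X_v\to0$ for some lattice vector $v\neq0$. After normalisation, these fields would converge to a nonzero Killing field while their periods tend to zero. This is absurd, and (i) follows. In particular the rescaled maps $(r^{-3}\nu,r^{-3}\nu_3,r^{-4}\mu)$ are locally uniformly Lipschitz and converge to a multi-moment map for $\Lie a$.

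The Lipschitz bound gives the upper bound in (ii) and the lower bound in (iii). If the lower bound in (ii) failed, we could lift the segment from $0$ to $m(x)$ and stop it at distance 1 from $T\cdot p$. The limit would be a connected set on which the multi-moment map vanishes and $d(T\cdot p,\cdot)$ is not constant. This contradicts Lemma \ref{lem:isolated}(i).

If $s/r_s^3\to0$, take $r=r_s$. By Lemma \ref{lem:isolated}(i), the limit of the cores is the single orbit $T\cdot p$. This orbit contains a fixed point of the stabiliser of each leg, so it is a point. But it has diameter 1. This proves (iii).

For (iv), rescale by $r=\max\{d(x,T\cdot p),r_s\}$. The graph becomes $\sigma\Gamma$ with $\sigma=s/r^3$. By (ii) and (iii), the pair $(\sigma,m(x))$ lies in a compact subset of $[0,\infty)\times\R^4$ that does not contain $(0,0)$. Hence a ball of definite radius about $m(x)$ is simple. By (i), Proposition \ref{prop:interior} applies at a definite scale around $x$.
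\end{proof}

\begin{proof}[Proof of Theorem \ref{mthm:large}]
Consider a limit of $(M_s,p)$, with lengths rescaled by $1/r$, where $s\to0$ and $s^{1/3}\leq r\leq1$. By Propositions \ref{prop:neck} and \ref{prop:end} and Lemma \ref{lem:limit}, the convergence is smooth and equivariant away from the base point. If $r=s^{1/3}$ it is smooth everywhere, and the limit has Euclidean volume growth and quadratic curvature decay. The choices $r=s^{1/3}$ and $r=1$ give the limits in (i) and (ii).

The tangent cones in the statement are limits with $s^{1/3}\ll r\ll1$. So they are $T$--invariant \gtwo--cones with smooth cross-section, and such tangent cones are unique by Colding--Minicozzi \cite{CM}. They are not $\R^7$, because \gtwo{} has rank 2.

To identify the diffeomorphism types, consider the function $\Lambda=|\nu|^6+|z|^4$ of the rescaled multi-moment map. It is proper on each limit, by Proposition \ref{prop:neck}(ii) and Proposition \ref{prop:end}. The differential $dm$ is onto away from the graph, and along an edge its image is the direction of the edge. So $\Lambda$ has no critical points over the complement of a bounded subset of $\R^4$, and this subset shrinks to the origin as $s/r^3\to0$. Moreover $\Lambda$ increases radially on the ALC end of $M_s$ and on each tangent cone. Hence all the level sets in question are diffeomorphic to $N$. This identifies the cross-sections, the smooth part of the limit in (ii), and the limit in (i) as claimed.

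Finally, $M$ has finite fundamental group. If the limit in (i) did not have holonomy \gtwo, its universal cover would split off a line. Since its curvature decays, it would then be $\R^7$. This is impossible, because the compact edges give closed minimal submanifolds.
\end{proof}

\section{Classification}\label{sec:class}

In this final section we combine Theorem \ref{mthm:main} with the symmetry extension theorem of \cite{FHN3}.

\begin{proof}[Proof of Theorem \ref{mthm:class}]
We may assume that the rate of $\varphi'$ lies in $(-3,-1)$. By \cite[Theorem 6]{FHN3}, the identity component of the symmetry group of the asymptotic model acts on $(M',\varphi')$, provided that closed and coclosed 3-forms $\rho$ of this rate are determined by $([\rho],[{\ast}\rho])$. This condition is verified in \cite[Theorem 9.1 and Remark 9.2]{FHN3} for regular $\Sigma$. Regularity is used there only to exclude homogeneous closed and coclosed 3-forms on $\Cone$ with rate in $(-3,-1)$, and Lemma \ref{lem:cone}(iii) excludes these for every toric cone. The connection at infinity has harmonic curvature, so the model is $T^3$--invariant. Hence $T^3$ acts on $M'$, and by averaging \cite{GK} we can make the chart at infinity equivariant.

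Suppose that the circle acts freely and put $B'=M'/S^1$. The manifold $M'$ is Ricci-flat and is exhausted by strictly mean-convex domains, so $\pi_1(N)\to\pi_1(M')$ is onto \cite{Lawson}. Therefore $H^1(B')=0$. The multi-moment map thus exists, and it identifies $B'/T^2$ with $\R^4$ as in Lemma \ref{lem:graph}(i). The Euler number $\chi(B')$ is the number of vertices of the graph.

Project the graph to the $\nu$-plane. Since the circle acts freely, each edge projects to a segment with primitive direction, and at each vertex these directions form a balanced unimodular triple. The unbounded directions are those of $\Cone$. So the image, counted with multiplicity, is a plane tropical curve with Newton polygon $\Pi$, and it is dual to a subdivision of $\Pi$ \cite{Mikhalkin}.

The cell dual to a point of the plane is a Minkowski sum. It has one summand, a triangle of area $\frac12$, for each vertex of the graph over that point, and one segment for each edge passing over it. Mixed areas are nonnegative, so $\chi(B')\leq2\Area(\Pi)$. Equality forces all mixed areas to vanish. Then no other part of the graph passes over the image of a vertex, and no two edges cross transversally. Parallel edges cannot overlap either: an overlap would end at a vertex, or else produce two legs with the same direction. So equality holds if and only if the projection is injective. In particular it holds for the manifolds of Theorem \ref{mthm:main}.

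Conversely, if the projection is injective, its image is the planar graph of a toric crepant resolution $B$ with a K\"ahler class $\kappa$. Proposition \ref{prop:open} and Corollary \ref{cor:compact} use only the graph, the end, and the vanishing of $H^1$, $H^5$ and $H^6$. The last two groups vanish for $B'$ by Poincar\'e duality. So $\varphi'$ lies on a path of solutions on $B'$ that reaches $\eps=0$. Proposition \ref{prop:rigid} then gives an equivariant diffeomorphism $B'\to B$ taking the period of $\varphi'$ to $\kappa$. Thus $\varphi'$ is a solution on $B$, and Theorem \ref{mthm:main} applies.
\end{proof}

\end{document}
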